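\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bdr}{\mathbb{R}}
\newcommand{\mcc}{\mathcal{C}}
\newcommand{\mcg}{\mathcal{G}}
\newcommand{\mcj}{\mathcal{J}}
\newcommand{\mcm}{\mathcal{M}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\mcr}{\mathcal{R}}
\newcommand{\mcs}{\mathcal{S}}
\newcommand{\veps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Classification of upstream waves]{\bf Steady periodic water waves with constant vorticity: the classification of upstream waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
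We classify the symmetric periodic gravity waves, with one crest per period and no surface stagnation point, that travel upstream on a flow of constant vorticity over a flat bed. The amplitude is arbitrary, and overhanging profiles and critical layers are allowed. The conformal formulation has exactly one such solution for each choice of the vorticity, the speed at the crest, the wave height and the ratio of trough depth to wavelength. The solution depends analytically on these four numbers, and its surface is free of self-intersections precisely when the last of them lies below a positive threshold. It follows that every physical wave of this kind can be deformed through physical waves to a laminar flow, and that overhanging waves exist with every height and every crest speed.
\end{abstract}

\maketitle

{\small\noindent{\it Keywords and Phrases}: water waves, vorticity, overhanging profiles, uniqueness, nodal domains.}

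\section{Introduction}

Seen from a frame that moves with it, a periodic gravity wave on a flow of constant vorticity $\gamma$ is described by a domain $\Omega$ of the $(X,Y)$-plane and a stream function $\psi$. The domain lies between the bed $Y=0$ and an unknown curve $\mcs$, both $\mcs$ and $\psi$ are $L$-periodic in the horizontal direction, and
\begin{subequations}\label{pb}
\begin{align}
&\Delta\psi=-\gamma\quad\text{in }\Omega,\\
&\psi=-m\quad\text{on }Y=0,\\
&\psi=0\quad\text{on }\mcs,\\
&|\nabla\psi|^2+2gY=Q\quad\text{on }\mcs.\label{bern}
\end{align}
\end{subequations}
The velocity is $(\psi_Y,-\psi_X)$, the flux $m$ and the Bernoulli constant $Q$ are real numbers, and $g>0$ is fixed. We consider waves which are symmetric, whose height decreases from crest to trough, and on whose surface $\nabla\psi\ne0$. Since the signs of $\psi$, $\gamma$ and $m$ may be changed together, we assume that $\psi_Y<0$ at the crest. The wave then travels \emph{upstream} if $\gamma>0$. We include the irrotational case $\gamma=0$.

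It is for upstream waves that computations show the most intricate behaviour \cite{DH,TP,VB}. Profiles overturn and touch themselves, and cat's eyes appear in the flow. Solution curves have folds and gaps, and some families of waves, shaped like stacks of discs, seem to be detached from the laminar flows. Constantin and Varvaruca \cite{CV} reduced (\ref{pb}) to an equation for one periodic function which accommodates all these geometries, and they found its small solutions. One would like to know what all of its solutions are, how many there are with given data, and how they fit together.

This paper answers these questions for the class of waves described above. Let $q_c$ be the speed of the fluid at the crest, $H$ the height of the crest above the trough, and $\delta$ the depth beneath the trough divided by $L$. We prove in Theorem \ref{main} that \emph{for every $\gamma\ge0$ and all positive $q_c$, $H$ and $\delta$ the equation of \cite{CV} has exactly one solution in this class, and that this solution depends analytically on the data}. Here self-intersecting surfaces are admitted, as they are in \cite{DH}. Theorem \ref{shape} then identifies the solutions of (\ref{pb}) among them: \emph{they are those with $\delta<\delta_*(\gamma,q_c,H)$, and $\delta_*$ is always positive}. Overturning is likewise governed by a single threshold in $\delta$, which is zero for large $\gamma$. As a result, no family is detached from the laminar flows once the depth and the wavelength are allowed to vary.

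Section 2 contains the formulation and some basic properties of solutions. In Section 3 we show that the linearized problem is invertible at every solution, and in Section 4 that solutions form a compact set when the four parameters do. The classification follows in Section 5 from a covering argument. Section 6 deals with the shape of the profiles. We do not treat downstream waves, infinite depth or waves with a stagnation point at the crest.

Let us comment on earlier work. Small waves with a critical layer were constructed in \cite{W} and \cite{CV}. Constantin, Strauss and Varvaruca \cite{CSV} continued them to a global curve, a method which says nothing about solutions off that curve. A priori bounds along it were found for downstream waves in \cite{CSV2} and for small adverse vorticity in \cite{HS}. Overhanging waves were obtained for weak gravity by Hur and Wheeler \cite{HW}, and in the solitary case by D\'avila, del Pino, Musso and Wheeler \cite{DPMW}. Cadiot and Haziot \cite{CH} proved with computer assistance that, for one choice of the parameters, the curve of \cite{CSV} overturns and then self-intersects. They also describe related work of Gon\c{c}alves for large depth. The published uniqueness results at large amplitude that we know of concern irrotational waves in restricted ranges; see \cite{Ko} and \cite[Proposition 3.5]{NE}.

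The work closest to ours in method is Lokharu's proof \cite{Lo} that extreme irrotational waves are convex. He divides an explicit solution of the linearized problem by $\psi_X$, follows a nodal arc from the crest, and applies the maximum principle to a conjugate function. Section 3 uses the same three devices. In our setting the solution of the linearized problem is arbitrary, the bed and the trough line both move, and the conclusion comes from playing the crest against the trough. In Section 4 we use an identity of Babenko type, in the spirit of \cite{CSV}. The bounds themselves rest on the fact that each portion of the fluid has a weight which must be supported.

\section{Formulation and basic properties}

We follow the notation of \cite{CV}. For $d>0$ let $\mcr_d=\{z=x+iy:-d<y<0\}$, and let $[w]$ be the mean of a $2\pi$-periodic function $w$. The Hilbert transform and the Dirichlet--Neumann operator of the strip are given by
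\[
\mcc_d(e^{inx})=-i\coth(nd)e^{inx}\quad(n\ne0),\qquad \mcc_d(1)=0,\qquad
\mcg_d(w)=[w]/d+\mcc_d(w').
\]
If $E$ is periodic and holomorphic in $\mcr_d$, smooth up to the boundary and real on $y=-d$, then its mean $[E]$ is the same on all horizontal lines, and
\be\label{conj}
\re E=[E]+\mcc_d(\im E)\quad\text{on }y=0.
\ee

Let $v\in C^{1,\alpha}_{2\pi}$ be even and positive. Let $V$ and $\zeta$ be the periodic harmonic functions in $\mcr_d$ which vanish on $y=-d$ and equal $v$ and $m+\gamma v^2/2$, respectively, on $y=0$. Let $Z=U+iV$ be holomorphic with $U(0,0)=0$. Then
\[
Z(z+2\pi)=Z(z)+L,\qquad L=2\pi/k,\qquad k=d/[v].
\]
Where $Z'\ne0$ we define $\psi$ locally by $\psi\circ Z=\zeta-m-\gamma V^2/2$. It satisfies the first three equations in (\ref{pb}). With our sign convention, (\ref{bern}) becomes
\be\label{eq}
q\,\big(v'^2+\mcg_d(v)^2\big)^{1/2}+\frac md+\gamma\big(\mcg_d(v^2/2)-v\,\mcg_d(v)\big)=0,
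\qquad q=(Q-2gv)^{1/2}.
\ee

By a \emph{wave} we mean a solution $(\gamma,Q,m,d,v)$ of (\ref{eq}), with $\gamma\ge0$, such that
\begin{itemize}
\item $v$ is even, positive, nonconstant, and nonincreasing on $[0,\pi]$;
\item $Q-2gv>0$ on $\bdr$, and $Z'\ne0$ in $\overline{\mcr_d}$.
\end{itemize}
A wave is \emph{physical} if $Z$ is injective on $y=0$. By \cite[Theorem 2.2]{CV}, physical waves correspond exactly to the $C^{1,\alpha}$ solutions of (\ref{pb}) described in the Introduction, with a crest on $X=0$. The proof of \cite[Theorem 4.1]{CV} uses injectivity only to obtain $Z'\ne0$, so every wave is smooth. The local theorem of \cite{KNS} then shows that $Z$ and $\psi$ are real-analytic up to the surface; see \cite[Remark 4.3]{CV}.

We put $\ell=L/2$ and
\[
Y_c=v(0),\quad Y_t=v(\pi),\quad q_c=q(0),\quad q_t=q(\pi),\quad H=Y_c-Y_t,\quad \delta=Y_t/L.
\]
Note that
\be\label{dd}
q_t^2=q_c^2+2gH,\qquad 2\pi\delta\le d\le2\pi\delta+kH.
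\ee
Let $\mcm$ be the set of all waves, with the topology of $\bdr^4\times W^{3,2}_{2\pi}$. Our object of study is the map
\[
\Pi:\mcm\to\mcp=[0,\infty)\times(0,\infty)^3,\qquad \Pi(\gamma,Q,m,d,v)=(\gamma,q_c,H,\delta).
\]

Let $R=(0,\pi)\times(-d,0)$ and $D=Z(R)$. The image of $\partial R$ consists of the crest $Z_c=(0,Y_c)$, the trough $Z_t=(\ell,Y_t)$, the open surface arc $\Sigma$ between them, and the union $\Gamma$ of
\[
\Gamma_c=\{0\}\times(0,Y_c),\qquad \Gamma_b=[0,\ell]\times\{0\},\qquad \Gamma_t=\{\ell\}\times(0,Y_t).
\]
Both $\Sigma$ and $\Gamma$ are oriented from $Z_c$ to $Z_t$. On $\Sigma$ we write $\sigma$ for arc length, $\theta=\arg Z'$, and $n=(-\sin\theta,\cos\theta)$ for the outer normal. Let
\[
\varphi=-\psi_X,\qquad f=\psi_Y+\gamma Y,\qquad F=f-i\varphi .
\]
The function $F$ is holomorphic, and $FZ'=\zeta_y+i\zeta_x$ in the strip. The vertical velocity $\varphi$ vanishes on $\Gamma$, and on the surface
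\be\label{Fs}
F-\gamma Y=-qe^{-i\theta}.
\ee
Since $\varphi_n=-f_\sigma$ and $q_\sigma=-g\sin\theta/q$, differentiation of (\ref{Fs}) gives
\be\label{rob}
\varphi_n=\rho\varphi\quad\text{on }\Sigma,\qquad
\rho=\frac{g\cos\theta}{q^2}+\frac\gamma q+\theta_\sigma.
\ee

The first lemma is close to the nodal analysis in \cite{CSV}.

\begin{lemma}\label{geom}
For every wave, $Z$ is injective on $\overline R$ and $-\pi\le\theta\le0$. Moreover $\varphi>0$ in $D\cup\Sigma$, and
\be\label{strict}
v'<0\ \text{ on }(0,\pi),\qquad v''(0)<0<v''(\pi).
\ee
There is a positive function $b$, equal to $\ell$ on $(0,Y_t]$, such that
\[
D=\{(X,Y):0<Y<Y_c,\ 0<X<b(Y)\}.
\]
The wave is physical if and only if $b<\ell$ on $(Y_t,Y_c)$.
\end{lemma}

\begin{proof}
The maximum principle gives $\im Z'=V_x<0$ in $R$. On the three lower sides of $R$ the function $Z'$ is real and nonzero, and it is positive since $V_y>0$ on the bed. Hence $-\pi\le\theta\le0$. The average of $Z'$ over any segment in $\overline R$ is nonzero, so $Z$ is injective.

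On $\Sigma$ we have $\varphi=-qv'/|Z'|\ge0$, so $\varphi>0$ in $D$. By (\ref{rob}) and the Hopf lemma, $\varphi>0$ on $\Sigma$. At $Z_c$ the leading term of $\varphi$ is a harmonic polynomial which is odd in $X$ and nonnegative in a quadrant. It is therefore a multiple of $X$ or of $X(Y-Y_c)$, and (\ref{rob}) excludes the latter. The same argument applies at $Z_t$, and (\ref{strict}) follows.

Thus $\Sigma$ is a graph $X=b(Y)$, and $b>0$ because $\Sigma$ does not meet $\Gamma_c$. The last assertion holds because the whole surface is obtained from $\overline\Sigma$ by repeated reflection in the lines $X=j\ell$.
\end{proof}

By the Hopf lemma we also have $\varphi_X>0$ on $\Gamma_c$, $\varphi_X<0$ on $\Gamma_t$, and $\varphi_Y>0$ on $\Gamma_b$ except at its endpoints.

\begin{lemma}\label{pic}
If $\chi$ is Lipschitz in $\overline D$ and vanishes on $\Gamma$, then
\[
\int_\Sigma\rho\chi^2\,d\sigma\le\iint_D|\nabla\chi|^2,
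\]
with equality only if $\chi$ is a multiple of $\varphi$.
\end{lemma}

\begin{proof}
For $\veps>0$, Picone's identity and (\ref{rob}) give
\[
\iint_D\Big|\nabla\chi-\frac{\chi\nabla\varphi}{\varphi+\veps}\Big|^2
=\iint_D|\nabla\chi|^2-\int_\Sigma\frac{\rho\varphi\chi^2}{\varphi+\veps}\,d\sigma.
\]
Let $\veps\to0$ and use Fatou's lemma.
\end{proof}

The pressure $P=\frac12(Q-|\nabla\psi|^2)-gY-\gamma\psi$ vanishes on the surface, and direct computation gives
\be\label{div}
\operatorname{div}(\varphi\psi_Y,\ \varphi^2+P)=-g,\qquad \operatorname{div}\nabla\psi=-\gamma.
\ee
The outer normal components of these two fields on the surface are $0$ and $-q$. Let $A(Y)$ be the area of the part of $D$ above the level $Y$.

\begin{lemma}\label{bal}
The function $f$ decreases along $\Gamma$, and in $\overline D$
\be\label{vel}
0\le\varphi\le q_t,\qquad -q_t\le f-\gamma Y_t\le q_t+\gamma H.
\ee
For $Y_t\le Y<Y_c$ we have $\psi\ge0$ and
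\be\label{weight}
2gA(Y)=\int_0^{b(Y)}\big(Q-2gY-\psi_Y^2+\varphi^2-2\gamma\psi\big)\,dX.
\ee
Furthermore,
\begin{gather}
2gA(Y_t)+\int_{\Gamma_b}(f-\gamma Y_t)^2\,dX\le q_t^2\ell,\label{bed}\\
q_cH\le\big(q_t+\gamma q_t^2/2g\big)\,\ell.\label{low}
\end{gather}
\end{lemma}

\begin{proof}
By the Cauchy--Riemann equations, $f$ has tangential derivative $-|\nabla\varphi|$ and zero normal derivative on $\Gamma$. So (\ref{vel}) follows from (\ref{Fs}) and the maximum principle. Since $\psi_X\le0$, we have $\psi\ge0$ for $Y\ge Y_t$. Integrating the first equation in (\ref{div}) above the level $Y$ gives (\ref{weight}).

On $Y=Y_t$ we have $\psi_Y^2-\varphi^2=\re(F-\gamma Y_t)^2$. Cauchy's theorem on $[0,\ell]\times[0,Y_t]$ moves the integral of this function to the bed, and (\ref{bed}) follows from (\ref{weight}). Finally, the second equation in (\ref{div}) gives
\[
q_cH\le\int_\Sigma q\,d\sigma=\gamma A(Y_t)-\int_0^\ell\psi_Y(X,Y_t)\,dX,
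\]
which implies (\ref{low}) by (\ref{vel}) and (\ref{bed}).
\end{proof}

\section{On the linearized problem}

In this section we show that the four parameters are local coordinates everywhere on $\mcm$. To compare profiles of equal height we put
\[
B(s)=b(Y_t+s),\qquad 0\le s\le H,
\]
so that $B(0)=\ell$ and $B(H)=0$.

\begin{theorem}\label{loc}
The map $\Pi$ is a local homeomorphism with real-analytic local inverses. For fixed $\gamma$, $q_c$ and $H$,
\be\label{mono}
\frac{\partial L}{\partial\delta}<0,\qquad
\frac{\partial Y_t}{\partial\delta}>0,\qquad
\frac{\partial B'(s)}{\partial\delta}>0\quad\text{for }0<s<H.
\ee
\end{theorem}

The proof rests on the following lemma, in which $a$ and $\beta$ will be the variations of $\ell$ and $Y_t$.

\begin{lemma}\label{nod}
Let $a,\beta\in\bdr$, and let $w\not\equiv0$ be harmonic near $\overline D$, with
\be\label{lin}
\begin{gathered}
w_n=\rho w\ \text{ on }\Sigma,\qquad w(Z_c)=w(Z_t)=0,\\
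w_X=0\ \text{ on }\Gamma_c,\qquad w_X=-\beta\varphi_Y\ \text{ on }\Gamma_b,\qquad w_X=a\varphi_X\ \text{ on }\Gamma_t.
\end{gathered}
\ee
Then $a\beta<0$, and $a\,(w/\varphi)_\sigma>0$ on $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $a\ge0$. The function $\tilde w=w-a\varphi$ agrees with $w$ on $\Gamma$, satisfies the same condition on $\Sigma$, and has $\tilde w_X=0$ on $\Gamma_t$. It is not identically zero, because $w_X=0\ne\varphi_X$ on $\Gamma_c$. A \emph{nodal domain} of $w$ is a component of $\{w\ne0\}$ in $\overline D$, and similarly for $\tilde w$. We first prove two facts.
\begin{itemize}
\item[(a)] Every nodal domain of $w$ or $\tilde w$ meets $\Gamma$.
\item[(b)] A nodal domain of $w$ which misses $\Sigma\cup\Gamma_b$ is negative and meets $\Gamma_t$. A nodal domain of $\tilde w$ which misses $\Sigma\cup\Gamma_b$ is positive and meets $\Gamma_c$.
\end{itemize}
Let $\chi$ equal $w$ on one nodal domain and zero elsewhere. Then $\chi$ is Lipschitz and
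\[
0<\iint_D|\nabla\chi|^2=\int_{\partial D}\chi\,w_n.
\]
If the domain misses $\Gamma$, equality holds in Lemma \ref{pic}. Then $w$ is a nonzero multiple of $\varphi$, contrary to the condition on $\Gamma_c$. If the domain misses $\Sigma\cup\Gamma_b$, the right-hand side is $a\int_{\Gamma_t}\chi\varphi_X$, so $\chi<0$ somewhere on $\Gamma_t$. The proof for $\tilde w$ is the same, since its outer normal derivative is zero on $\Gamma_t$ and equals $a\varphi_X\ge0$ on $\Gamma_c$.

Next we look at the crest. There $w$ is even in $X$, and $w_Y=\rho w=0$. In polar coordinates about $Z_c$, with $\vartheta$ measured from the downward vertical,
\[
w=c\,r^j\cos j\vartheta+O(r^{j+1}),\qquad c\ne0,\quad j\ge2.
\]
For small $r$, the sector $0\le\vartheta\le\pi/4j$ lies in a nodal domain $N_1$. The ray $\vartheta=3\pi/4j$ enters $D$, and it lies in a nodal domain $N_2$ of the opposite sign. Each point of $N_i\cap\Gamma$ can be joined to $Z_c$ by a crosscut of $D$ running in $N_i$. By (a) there is such a crosscut in $N_2$, and $N_1$ lies on the side of it which contains the top of $\Gamma_c$. Hence $N_1$ misses $\Sigma$, and $N_1\cap\Gamma$ precedes $N_2\cap\Gamma$ along $\Gamma$.

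In the same way, $\tilde w$ has nodal domains $\tilde N_1$ and $\tilde N_2$ of opposite signs issuing from $Z_t$, such that $\tilde N_1$ misses $\Sigma$ and $\tilde N_1\cap\Gamma$ follows $\tilde N_2\cap\Gamma$.

The negative one of $N_1,N_2$ contains a point $p_-\in\Gamma_b\cup\Gamma_t$. If it is $N_1$, this follows from (b). If it is $N_2$, then $N_1$ meets $\Gamma_b$ by (b), and any point of $N_2\cap\Gamma$ will do. Likewise, the positive one of $\tilde N_1,\tilde N_2$ contains a point $p_+\in\Gamma_c\cup\Gamma_b$. We have $w<0$ on the crosscut from $Z_c$ to $p_-$, and $w>a\varphi\ge0$ on the crosscut from $Z_t$ to $p_+$. These crosscuts are therefore disjoint, and so $p_-$ precedes $p_+$. It follows that both points lie on $\Gamma_b$. Since $w(p_-)<0<w(p_+)$, we conclude that $\beta<0$. If $a$ were zero, the same argument applied to $-w$ would give $\beta>0$. Thus $a>0>\beta$.

We now know that $w$ increases along $\Gamma_b$. Suppose that a positive nodal domain of $w$ contains a point of $\Gamma$ preceding $p_-$. The first crosscut separates it from $\Sigma$ and from the part of $\Gamma_b$ beyond $p_-$, while $w<0$ on the rest of $\Gamma_b$. This contradicts (b). Similarly $\tilde w\ge0$ on $\Gamma$ beyond $p_+$. So there is a point of $\Gamma_b$ such that, along $\Gamma$, we have $w\le0$ before it and $w\ge0$ after it.

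As in \cite{Lo}, define $\Phi$ by
\[
\Phi_X=w\varphi_Y-\varphi w_Y,\qquad \Phi_Y=\varphi w_X-w\varphi_X,\qquad \Phi(Z_c)=0.
\]
Then $\operatorname{div}(\varphi^{-2}\nabla\Phi)=0$ in $D$, and $\Phi=0$ on $\overline\Sigma$ by (\ref{rob}) and (\ref{lin}). The derivative of $\Phi$ along $\Gamma$ is $w|\nabla\varphi|$, so $\Phi\le0$ and $\Phi\not\equiv0$ on $\Gamma$. The strong maximum principle gives $\Phi<0$ in $D$. By the Hopf lemma, $\varphi^2(w/\varphi)_\sigma=\Phi_n>0$ on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
Consider the system formed by (\ref{eq}), with $Q=q_c^2+2gv(0)$, and the constraints
\be\label{con}
v(0)-v(\pi)=H,\qquad v(\pi)=2\pi\delta[v]/d.
\ee
Near a wave it defines a map of $(v,d,m)$ from $W^{3,2}_{2\pi,e}\times\bdr^2$ to $W^{2,2}_{2\pi,e}\times\bdr^2$, where $e$ indicates even functions. This map is real-analytic, jointly with the parameters. Up to compact terms, the linearization of (\ref{eq}) is
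\[
\dot v\mapsto q\big(\cos\theta\;\mcc_d(\dot v')+\sin\theta\;\dot v'\big).
\]
This operator is elliptic and preserves evenness. Both properties persist when the odd periodic function $\theta$ is replaced by $\tau\theta$, $0\le\tau\le1$. The linearized system is therefore Fredholm of index zero.

Let $(\dot v,\dot d,\dot m)$ satisfy the linearization of (\ref{eq}) and of the first constraint. By ellipticity $\dot v$ is smooth. Put $\beta=\dot v(0)=\dot v(\pi)$, and let $a$ be the variation of $\ell$. Form $Z_\tau$ and $\psi_\tau$ from $(v,d,m)+\tau(\dot v,\dot d,\dot m)$, and translate them vertically by $-\tau\beta$. The crest and the trough then keep their heights, the bed is at $Y=-\tau\beta$, and (\ref{bern}) holds up to $O(\tau^2)$ with the original $Q$.

The function $w=\partial_\tau\psi_\tau|_{\tau=0}$ is harmonic and smooth up to the boundary. Let $\nu$ be the normal velocity of the surface. The two surface conditions give
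\[
w=q\nu,\qquad -qw_n+\nu\,(g\cos\theta-q\psi_{nn})=0.
\]
Since $\psi_{nn}=-\gamma-q\theta_\sigma$, we get $w_n=\rho w$. In particular $w$ continues analytically across the surface \cite{MN}. Also $\nu=0$ at $Z_c$ and $Z_t$. Differentiating the conditions on the other three sides gives $w_X=0$ on $\Gamma_c$, $w_X+a\psi_{XX}=0$ on $\Gamma_t$, and $w-\beta\psi_Y=-\dot m$ on $\Gamma_b$. Thus (\ref{lin}) holds. Moreover $\varphi=-q\sin\theta$ and $\nu=-\dot B\sin\theta$, so $w/\varphi=\dot B$ on $\Sigma$.

Suppose that $w\equiv0$. Then $a=\beta=\dot m=0$ and $\nu=0$. The holomorphic function $\dot Z/Z'$ is periodic, with imaginary part $0$ on $y=0$ and $\dot d$ on $y=-d$. Hence $\dot d=0$ and $\dot Z/Z'$ is a real constant, which vanishes because $\re\dot Z(0)=0$. So $w\equiv0$ only if $(\dot v,\dot d,\dot m)=0$.

The linearization of the second constraint is $\beta=2\delta a$. By Lemma \ref{nod} it forces $w\equiv0$. The linearized system is thus invertible, and the analytic implicit function theorem applies. The nearby solutions with $\gamma\ge0$ are waves, because of (\ref{strict}).

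For the derivative of the solution with respect to $\delta$ we have instead $\beta=2\delta a+L$. Since $a\beta<0$, this gives $a<0<\beta$. Then $\dot B_\sigma<0$ by Lemma \ref{nod}, and (\ref{mono}) follows because $s$ decreases along $\Sigma$.
\end{proof}

\section{Compactness}

The result of this section is that waves cannot degenerate while their parameters stay in a compact set.

\begin{theorem}\label{comp}
If $K\subset\mcp$ is compact, then so is $\Pi^{-1}(K)$.
\end{theorem}

We begin with an upper bound for the wavelength.

\begin{lemma}\label{up}
Every wave satisfies $\ g/k\le q_t^2\big(2+(q_t/q_c)^2\coth2\pi\delta\big)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{pic} to $\chi=\sin x\,\sinh(y+d)/\sinh d$, whose Dirichlet integral is $\frac\pi2\coth d$. Since $\gamma\ge0$ and $-\pi\le\theta\le0$,
\[
g\int_0^\pi\frac{U_x(x,0)\sin^2x}{q^2}\,dx
\le\frac\pi2\coth d+\int_0^\pi\theta\sin2x\,dx\le\frac\pi2\coth d+\pi.
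\]
The harmonic function $U-x/k$ vanishes on the vertical sides of $R$. Its outer normal derivative is $0$ on the bottom and $-v'\ge0$ on the top. Hence its trace $u_0=\mcc_d(v)$ is nonnegative on $[0,\pi]$. As $q$ increases there, integration by parts gives
\[
\int_0^\pi\frac{u_0'\sin^2x}{q^2}\,dx\ge-\frac1{q_c^2}\int_0^\pi u_0\,dx\ge-\frac{\pi H\coth d}{q_c^2},
\]
where we used that $\mcc_d$ has norm $\coth d$ on $L^2_{2\pi}$. The remaining part $1/k$ of $U_x$ contributes at least $\pi/(2kq_t^2)$ to the integral. The result follows from (\ref{dd}).
\end{proof}

We also need a form of the equation that remains elliptic where $Z'$ is small. By (\ref{Fs}), on $y=0$,
\be\label{FZ}
FZ'=\gamma vZ'-q|Z'|,\qquad
F^2Z'=q^2\overline{Z'}+2\gamma vFZ'-\gamma^2v^2Z'.
\ee
Let $\alpha_j=[F^jZ']$. Applying (\ref{conj}) to $Z'$, $FZ'$ and $F^2Z'$, we obtain
\be\label{bab}
(q^2-\gamma^2v^2)\Big(\frac1k+\mcc_d(v')\Big)+2\gamma v\big(\alpha_1+\gamma\,\mcc_d(vv')\big)
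=\alpha_2+\mcc_d\big((\gamma^2v^2-q^2)v'\big).
\ee

\begin{proof}[Proof of Theorem \ref{comp}]
All bounds below depend only on $K$. By (\ref{low}), Lemma \ref{up} and (\ref{dd}), the numbers $k$, $d$ and $Y_t$ lie in a compact subset of $(0,\infty)$. So $Y_c$ and $Q$ are bounded, and by (\ref{bed}) so is the area of $D$. By (\ref{vel}), $F$ and $\nabla\psi$ are bounded. Integrating $\psi_Y$ vertically from the surface, we see that $\psi$, $m$ and $P$ are bounded. Since $Z'>0$ on the bed, $\alpha_1$ and $\alpha_2$ are bounded.

Fix $x_0\in\bdr$, and let $r<r_0=\min\{d,\pi\}$. Consider the half-disc in $\mcr_d$ with centre $x_0$ and radius $r$. Let $\lambda(r)$ and $\Lambda(r)$ be the lengths of the images under $Z$ of its diameter and of its circular arc. We pull (\ref{div}) back by $Z$ and integrate over the half-disc, which does not require $Z$ to be injective. The first equation bounds the area of the image by $C\Lambda(r)$. The second then gives $\lambda(r)\le C\Lambda(r)$. By the Cauchy--Schwarz inequality,
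\[
\lambda(r)^2\log\frac{r_0}r\le C\int_r^{r_0}\frac{\Lambda(\tau)^2}{\tau}\,d\tau\le C\iint_R|Z'|^2\le C.
\]
Thus the functions $v$ are equicontinuous. By Lemma \ref{der} in the Appendix, all their derivatives are bounded.

Any sequence in $\Pi^{-1}(K)$ therefore has a subsequence along which the constants converge, and $v$, $Z$ and $\zeta$ converge with all derivatives. We use the same letters for the limit. It solves (\ref{eq}) and has all the properties of a wave, except possibly that $Z'\ne0$ in $\overline R$.

We still have $V_x<0$ in $R$, and $V_y>0$ on the bed by the Hopf lemma. On $x=0$ we have $V_{yy}=-V_{xx}\ge0$, so $V_y>0$ there. On $x=\pi$ we have $V_{yy}\le0$, so $V_y(\pi,y)\ge V_y(\pi,0)\ge0$. It remains to exclude a zero of $Z'$ at a point $x_0\in(0,\pi]$ of the top side. By (\ref{eq}), $|Z'|$ is a smooth nonnegative function on $y=0$. At a zero it is $O(|x-x_0|^2)$, so $Z''(x_0)=0$. If $x_0<\pi$, this contradicts the Hopf lemma for $V_x$.

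Suppose that $x_0=\pi$. By Serrin's corner lemma \cite{Se}, the first and second derivatives of $V_x$ do not all vanish at this corner. Hence
\[
Z'(z)=c(z-\pi)^2+O(|z-\pi|^3),\qquad c\ne0.
\]
Here $c$ is real because $Z'$ is real on $x=\pi$, and $c<0$ because $\im Z'<0$ in $R$. The function $F=(\zeta_y+i\zeta_x)/Z'$ is bounded and its numerator is smooth, so by Taylor's formula it is continuous at $\pi$. Letting $x\to\pi$ in the first equation of (\ref{FZ}), we find
\[
F(\pi)=\gamma Y_t+q_t.
\]
The monotonicity of $f$ along $\Gamma$ persists in the limit, so $f-\gamma Y_t\ge q_t$ on the bed. Inequality (\ref{bed}) persists as well, and in it
\[
A(Y_t)=-\int_0^\pi U(x,0)\,v'\,dx\ge-\frac1k\int_0^\pi x\,v'\,dx>0,
\]
since $u_0\ge0$. This is a contradiction, and so the limit is a wave.
\end{proof}

\section{Global classification}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
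For every $\gamma\ge0$, $q_c>0$, $H>0$ and $\delta>0$ there is exactly one wave with vorticity $\gamma$, crest speed $q_c$, height $H$ and trough depth $\delta L$. The map $\Pi:\mcm\to\mcp$ is a homeomorphism, and its inverse is real-analytic.
\end{theorem}

\begin{remark}{\rm
In view of (\ref{mono}), two waves with the same $\gamma$, $q_c$ and $H$ coincide if they have the same wavelength, or if they have the same trough depth. In particular a wave is determined by $\gamma$, $Q$ and the heights of its crest and trough above the bed.}
\end{remark}

\begin{remark}{\rm
Nothing has been assumed about the streamline pattern. If $\gamma Y_t>q_t$, then (\ref{vel}) shows that $\psi_Y>0$ on the bed, so the flow reverses and has stagnation points beneath the crest and the trough. By (\ref{low}), this happens for every $\gamma>0$ once $\delta$ is large.}
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
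By Theorems \ref{loc} and \ref{comp}, $\Pi$ is a proper local homeomorphism into the connected, locally compact space $\mcp$. All points of $\mcp$ therefore have the same finite number of preimages. This number is positive, since $\mcm$ contains the small waves which bifurcate at $\lambda_-$ in \cite[Theorem 5.2]{CV}. It suffices to show that there is at most one wave when $\gamma=0$, $q_c$ and $\delta$ are fixed, and $H$ is small.

Write $v=[v]+H\omega$ and $\tilde\omega=\omega(0)-\omega$, so that $|\omega|\le1$ and $|\tilde\omega|\le1$. Subtracting from (\ref{bab}) its mean, and using (\ref{con}), we obtain
\be\label{small}
\begin{gathered}
q_c^2\,\mcc_d(\omega')-\frac gk\,\omega+gH\big(\mathcal N-[\mathcal N]\big)=0,\qquad
\omega(0)-\omega(\pi)=1,\\
\text{where}\quad \mathcal N=\tilde\omega\,\mcc_d(\omega')+\mcc_d(\tilde\omega\omega'),\qquad d=2\pi\delta-kH\omega(\pi).
\end{gathered}
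\ee
Since $d\ge2\pi\delta$, we have $\|\mathcal N\|_{L^2}\le C\|\omega'\|_{L^2}$. For small $H$ it follows that
\[
c\le\|\omega'\|_{L^2}\le C/k,
\]
with $c>0$. Together with Lemma \ref{up}, this bounds $k$, $1/k$ and $\|\omega'\|_{L^2}$.

Along any sequence of waves with $H\to0$, a subsequence of $(\omega,k)$ thus converges in $L^2_{2\pi}\times\bdr$, and then by (\ref{small}) in $W^{1,2}_{2\pi}\times\bdr$. The limit $\omega$ is an even eigenfunction of $\mcg_{2\pi\delta}$ which is monotone on $[0,\pi]$. Hence the limit is
\[
\omega_0=\tfrac12\cos x,\qquad k_0=g\tanh(2\pi\delta)/q_c^2.
\]
At this point and $H=0$, the linearization of (\ref{small}) is
\[
(\dot\omega,\dot k)\mapsto\Big(q_c^2\,\mcc_{2\pi\delta}(\dot\omega')-\frac g{k_0}\dot\omega+\frac{g\dot k}{2k_0^2}\cos x,\ \ \dot\omega(0)-\dot\omega(\pi)\Big).
\]
On even functions of zero mean this is an isomorphism from $W^{1,2}_{2\pi}\times\bdr$ onto $L^2_{2\pi}\times\bdr$, as one sees from Fourier series. By the implicit function theorem, $(\omega,k)$ is unique for small $H$. This pair determines $d$, $v$, $Q$ and $m$, which completes the proof.
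\end{proof}

\section{Overhanging and touching profiles}

It remains to decide which waves are physical. By Lemma \ref{geom} the condition is that $B<\ell$ on $(0,H)$. We call a wave \emph{touching} if $B\le\ell$ with equality at some point of $(0,H)$, and \emph{overhanging} if $B'>0$ somewhere.

\begin{theorem}\label{shape}
Fix $\gamma\ge0$, $q_c>0$ and $H>0$. There are $\delta_*\in(0,\infty]$ and $\delta_o\in[0,\delta_*]$ for which the following hold.
\begin{itemize}
\item[(i)] The wave is physical if and only if $\delta<\delta_*$. It is overhanging if and only if $\delta>\delta_o$.
\item[(ii)] If $\delta_*<\infty$, then $\delta_o<\delta_*$, and $\delta=\delta_*$ gives the only touching wave.
\item[(iii)] As $\delta\to0$, the depth $Y_t$ tends to a positive limit and $L\to\infty$.
\item[(iv)] If $\gamma$ exceeds a number depending only on $g$, $q_c$ and $H$, then $\delta_o=0$.
\end{itemize}
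\end{theorem}

Thus (\ref{pb}) has solutions with any prescribed $\gamma\ge0$, $q_c$ and $H$, and for large $\gamma$ all those in our class overhang. The self-intersecting solutions found in \cite{CH} show that $\delta_*$ can be finite.

\begin{corollary}\label{conn}
For each $\gamma\ge0$ the physical waves with vorticity $\gamma$ form a path-connected set. In particular, each of them is joined through physical waves of the same vorticity to those which bifurcate from a laminar flow.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{shape}]
By (\ref{mono}), both $B'(s)$ and $B(s)-\ell=\int_0^sB'$ are strictly increasing in $\delta$. To overhang is an open condition on $\mcm$. So is to be physical, because $Z'>0$ at the trough. This gives (i) with some $\delta_o,\delta_*\in[0,\infty]$. Since $B'<0$ near $s=0$, a wave which is not physical must overhang. Hence $\delta_o\le\delta_*$, and (ii) follows once we know that $\delta_*>0$.

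\smallskip
\emph{Proof of (iii).} Let $\delta\le1$. Then $Y_t$, $\nabla\psi$ and $\psi$ are uniformly bounded, by (\ref{mono}) and (\ref{vel}). Comparison with the wave for $\delta=1$, which satisfies (\ref{strict}), gives positive constants $C_0$, $c$ and $\veps<H$ such that
\be\label{back}
\int_0^H\max\{B',0\}\,ds\le C_0,\qquad B'(s)\le-c\,s^{-1/2}\quad\text{for }0<s\le\veps.
\ee
For an interval $J\subset(0,\ell)$, let $\chi(X)\ge0$ be a fixed nonzero function in $C_c^\infty(0,1)$, rescaled to $J$. Green's identity for $\psi$ and $Y\chi$ reads
\[
\int_\Sigma\chi\Big(qY\,d\sigma+\big(m-\tfrac12\gamma Y^2\big)\,dX\Big)=\iint_D\psi Y\chi''.
\]
Integrating $\psi_Y$ over $\Gamma_t$ and using (\ref{vel}) gives $m\ge\frac12\gamma Y_t^2-q_tY_t$. Since $d\sigma\ge dX$, it follows that
\be\label{green}
\int_\Sigma\chi E\,dX\le\iint_D\psi Y\chi'',\qquad
E(s)=qY-q_tY_t-\tfrac12\gamma(Y^2-Y_t^2),
\ee
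where $Y=Y_t+s$ and $q^2=q_t^2-2gs$. Note that $E(0)=0$, and that
\be\label{Ep}
E'(s)=q-(g/q+\gamma)Y
\ee
is strictly decreasing.

Suppose that $Y_t\to0$. Fix $s_1\in(0,\veps]$ with $\gamma s_1\le q_c/2$, and let $J=(B(s_1),B(s_1/2))$. Then $|J|^2\ge c's_1$ by (\ref{back}). The derivation of (\ref{green}) applies equally to the arc $s_1/2<s<s_1$ and the part of $D$ vertically below it. For small $\delta$ we have $E\ge q_cs_1/4$ on this arc, and $Y+|\psi|\le Cs_1$ below it. Thus $s_1|J|\le Cs_1^3/|J|$, with $C$ independent of $s_1$. This is false for small $s_1$. So $Y_t$ has a positive limit, and $L=Y_t/\delta\to\infty$.

\smallskip
\emph{Proof that $\delta_*>0$.} By (\ref{back}), $B<\ell$ on $(0,\veps]$ and $B\le B(\veps)+C_0$ on $[\veps,H]$. In view of (iii), it suffices to show that $B(\veps)$ stays bounded as $\delta\to0$.

Suppose that it does not. For $s'<s''$ the difference $B(s')-B(s'')$ increases as $\delta$ decreases. By bisection we find intervals $[s',s'']$, shrinking to a point $s_*\in[\veps,H]$, for each of which this difference tends to infinity. Take
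\[
J=\big(B(s'')+C_0,\ B(s')-C_0\big).
\]
Then $|J|\to\infty$. By (\ref{back}), $J\subset(0,\ell)$, and every point of $\Sigma$ with $X\in J$ has $s\in[s',s'']$. Also by (\ref{back}), the negative part of the measure $dX$ on $\Sigma$ has mass at most $C_0$. The right-hand side of (\ref{green}) is $O(1/|J|)$. We divide by $|J|$, let $\delta\to0$, and then shrink $[s',s'']$. This gives $E(s_*)\le0$, where $E$ is formed with the limiting value of $Y_t$.

On the other hand, Lemma \ref{pic} applied to $Y\chi$ gives
\[
\int_\Sigma\Big(\frac g{q^2}+\frac\gamma q\Big)Y^2\chi^2\,dX+\int_\Sigma Y^2\chi^2\,d\theta
\le\int_\Sigma Y\chi^2\,dX+O(1/|J|).
\]
The second integral is bounded, since $|\theta|\le\pi$ and $Y^2\chi^2$ has uniformly bounded variation along $\Sigma$. The same limiting procedure and (\ref{Ep}) yield $E'(s_*)\ge0$. As $E$ is strictly concave and $E(0)=0$, we get $E(s_*)>0$, a contradiction.

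\smallskip
\emph{Proof of (iv).} Measure lengths in units of $q_c/\gamma$ and velocities in units of $q_c$. Then $\gamma=q_c=1$ and $q_t$ is a fixed number, on which alone the constants below depend. Let $N\ge6$. If the original vorticity is large enough, then $g\le N^{-2}$ and $H\ge2N$ in the new units. With $\eta=Y_c-Y$, we have $1\le q^2\le1+4/N\le2$ for $\eta\le2N$. Suppose that, for some $\delta$, the wave does not overhang, so that $\cos\theta\ge0$.

We claim that $b\le3$ for $\eta\le N$. Otherwise the disc of radius $3$ centred on $\Gamma_c$ at $\eta=N+3$ lies in the fluid, above the trough level. Raise it until it touches the surface. Since $\psi\ge0$ on its boundary, $\psi\ge(9-r^2)/4$ inside it, where $r$ is the distance from the centre. Then $q\ge3/2$ at the point of contact, which is impossible.

Put $u=\psi_Y$. Since $\int_0^b\psi\,dX=\int_0^bX\varphi\,dX$, identity (\ref{weight}) becomes
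\be\label{usq}
\int_0^bu^2\,dX=q^2b+\int_0^b(\varphi^2-2X\varphi)\,dX-2gA.
\ee
By (\ref{vel}), this is at most $C$ for $\eta\le N$. On $\Sigma$ we have $u=-q\cos\theta$ and $u_n=\varphi_\sigma-\cos\theta$, so
\[
uu_n\le q^2\theta_\sigma\cos^2\theta+q\cos\theta.
\]
Now let $\chi=\max\{1-\eta/N,0\}$. Then $\int_\Sigma\chi^2\cos\theta\,d\sigma\le3$, and $\chi^2q^2$ has uniformly bounded variation along $\Sigma$. Therefore
\[
\iint_D|\nabla(\chi u)|^2=\iint_Du^2|\nabla\chi|^2+\int_\Sigma\chi^2uu_n\,d\sigma\le C,
\qquad\int_\Sigma\chi^2u^2\,d\sigma\le6.
\]
So there is a level with $0<\eta<N/2$ on which
\[
\int_0^b|\nabla u|^2\,dX+u(b,Y)^2\le C/N.
\]
On this level $|u|\le CN^{-1/2}$. From $\varphi_X=1+u_Y$ we get $\varphi(b,Y)=b+O(N^{-1/2})$, while $\varphi(b,Y)^2=q^2-u(b,Y)^2=1+O(1/N)$. Hence $b=1+O(N^{-1/2})$, and (\ref{usq}) gives
\[
C/N\ge b-b^3/3-6gN\ge\tfrac23-CN^{-1/2}.
\]
This is false for large $N$, and the proof is complete.
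\end{proof}

\begin{proof}[Proof of Corollary \ref{conn}]
Given two physical waves, join their values of $(q_c,H)$ by a segment. The physical waves form an open set. By Theorem \ref{shape} and compactness of the segment, there is $\delta_1>0$ such that all waves over the segment with $\delta\le\delta_1$ are physical. We may take $\delta_1$ smaller than the two given values of $\delta$. Decrease $\delta$ to $\delta_1$, move along the segment, and increase $\delta$ again. By Theorem \ref{shape}(i) this path consists of physical waves.
\end{proof}

\appendix
\section{Bounds for the derivatives}

\begin{lemma}\label{der}
Consider a family of smooth solutions of {\rm(\ref{bab})}, with $q^2=Q-2gv$, for which $d$, $k$ and the values of $q$ lie in a compact subset of $(0,\infty)$. Suppose that $\gamma$, $\alpha_1$, $\alpha_2$, $\|v\|_{L^\infty}$ and $\|v'\|_{L^1}$ are bounded, and that the functions $v$ are equicontinuous. Then they are bounded in $W^{j,2}_{2\pi}$ for every $j$.
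\end{lemma}

For waves the bound on $v'$ is automatic, since $\|v'\|_{L^1}=2H$.

\begin{proof}
With the commutator $\mcj(w)=v\,\mcc_d(w)-\mcc_d(vw)$, equation (\ref{bab}) takes the form
\be\label{bab2}
2q^2\,\mcc_d(v')=p(v)+(\gamma^2v-2g)\,\mcj(v')-\gamma^2\mcj(vv'),
\ee
where $p$ is a quadratic polynomial with bounded coefficients. By \cite[Section 3]{CV}, $\mcc_d$ and $-\mcc_d^{-1}$ differ from the usual periodic Hilbert transform by convolutions with smooth kernels. They are thus bounded on functions of zero mean in $L^2$ and $L^4$, uniformly in $d$.

Given $\veps>0$, equicontinuity allows us to write $v=v_1+v_2$ by mollification, where $\|v_1\|_{L^\infty}\le\veps$ and each derivative of $v_2$ is bounded in terms of $\veps$. The commutator of $v_2$ with $\mcc_d$ has a smooth kernel. Hence, for $r=2,4$ and $j\ge0$,
\be\label{com}
\|\mcj(w^{(j)})\|_{L^r}\le C\veps\|w^{(j)}\|_{L^r}+C_{\veps,j}\|w\|_{L^1}.
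\ee
With $r=4$ and $j=0$, (\ref{bab2}) gives $\|v'\|_{L^4}\le C\veps\|v'\|_{L^4}+C_\veps$. So $v'$ is bounded in $L^4$.

Suppose that $v$ is bounded in $W^{j,2}_{2\pi}$ for some $j\ge1$, and differentiate (\ref{bab2}) $j$ times. On the right-hand side, $v^{(j+1)}$ occurs only in $\mcj(v^{(j+1)})$ and $\mcj((vv')^{(j)})$. On the left it occurs only in $2q^2\mcc_d(v^{(j+1)})$. All other terms are bounded in $L^2$. For $j=1$ this follows from the $L^4$ bound. For $j\ge2$ it holds because at most one factor in each term carries $j$ derivatives, and the others are bounded in $W^{1,2}_{2\pi}\subset L^\infty$. By (\ref{com}),
\[
\|v^{(j+1)}\|_{L^2}\le C\veps\|v^{(j+1)}\|_{L^2}+C_{\veps,j}.
\]
Choosing $\veps$ small completes the induction.
\end{proof}

\end{document}
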